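\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\sD}{\mathscr D}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\newcounter{ctr}[section]
\numberwithin{ctr}{section}
\numberwithin{equation}{ctr}
\newcounter{ltr}
\renewcommand{\theltr}{\Alph{ltr}}

\theoremstyle{plain}
\newtheorem{theorem}[ctr]{Theorem}
\newtheorem{proposition}[ctr]{Proposition}
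\newtheorem{lemma}[ctr]{Lemma}
\newtheorem{corollary}[ctr]{Corollary}
\newtheorem{introtheorem}[ltr]{Theorem}
\newtheorem{introcorollary}[ltr]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[ctr]{Definition}
\newtheorem{example}[ctr]{Example}
\newtheorem{remark}[ctr]{Remark}
\newtheorem{para}[ctr]{}
\newtheorem{question}[ctr]{Question}

\title{The saturated de Rham--Witt complex\\ and the Du Bois complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, integrally, the saturated de Rham--Witt complex of a variety with arbitrary singularities, provided the characteristic is large relative to the equations of the variety. It is the direct sum of the $p$-completed Du Bois complex and an explicit torsion complex. For a proper variety, its cohomology modulo torsion is the lattice in rigid cohomology predicted by cdh descent, and Frobenius on this lattice recovers Deligne's Hodge numbers. For isolated singularities the torsion is read off from a spectral sequence in characteristic zero. We give a surface for which the torsion is nonzero at every large prime, so that integral cdh descent fails.
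\end{abstract}

\section{Introduction}

\begin{para}
Fix a perfect field $k$ of characteristic $p>0$, and write $\sigma$ for the Frobenius of $W=W(k)$. Bhatt, Lurie and Mathew \cite{BLM} attach to every $k$-scheme $X$ its \emph{saturated de Rham--Witt complex} $\W\Omega^*_X$. For smooth $X$ this is the complex $W\Omega_X^*$ of \cite{Ill79}, so it computes crystalline cohomology. This paper asks what it computes when $X$ is singular.
\end{para}

\begin{para}
Three earlier results are relevant. By \cite[\S1.2]{BLM}, the sheaf $\cH^0(\W\Omega_X^*/p)$ is the structure sheaf of the seminormalization of $X$; the authors note there that they know no such description in higher degrees. Ogus \cite{Ogus} computed the complex for toroidal singularities. For arbitrary singularities there is the following theorem \cite{Fer}, which we will use.
\end{para}

\begin{theorem}\label{thm:fernando}
(Fernando) If $X$ is of finite type over $k$, then $\W\Omega^i_X=0$ for $i>\dim X$.
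\end{theorem}

\begin{para}
Fernando offers this as evidence that $\W\Omega^*$ resembles \'etale cohomology, and in support of Illusie's question whether, for proper $X$, it is an integral model of rigid cohomology (see \cite[\S5]{Fer} and the report \cite{Ill21}). Behind that question lies a finer one: \emph{which} integral theory is it? The natural candidate is the crystalline cohomology of a hyperresolution. This is what cdh descent would force, and under hypotheses on resolution of singularities it is the theory of Ertl, Shiho and Sprang \cite{ESS}. We answer the finer question in large characteristic. The candidate is correct modulo torsion, and it is a direct summand, but in general there is a nonzero complement.
\end{para}

\begin{para}\label{para:intro_setup}
Let $A$ be a finitely generated domain with fraction field $Q$ of characteristic zero. Let $\cX$ be a separated $A$-scheme of finite type, with $d=\dim \cX_Q$. After one nonzero element of $A$ is inverted, a hyperresolution of $\cX_Q$ spreads out to $\epsilon\colon\cX_\bullet\to\cX$, and these data are \emph{admissible} in the sense of Definition \ref{def:admissible}. We then call every fibre $X=\cX\otimes_Ak$ an \emph{admissible $k$-scheme}, and we choose a lift $A\to W$ of $A\to k$.

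Admissibility places no restriction on the type of the singularities. For example, given $a$ and $b$, there is a $p_0$ such that for $p>p_0$ \emph{every} subscheme of $\mathbb P^a_k$ cut out by forms of degree $\leq b$ is admissible (Lemma \ref{lem:bounded}).

The Du Bois complex $\DB^\bullet=R\epsilon_*\Omega^\bullet_{\cX_\bullet/A}$ of \cite{DB} is represented by a double complex $K$ whose $i$-th column represents $\DB^i$. Write $\cH^{i,j}=\cH^j(\DB^i)$. For each $j$, these coherent sheaves form a complex $\cH^{\bullet,j}$ under the exterior derivative. Let $e\leq d$ be the largest $j$ with $\cH^{\bullet,j}\neq0$, and let $\tau_{\leq j}$ denote canonical truncation of every column. Put
$$
M=R\epsilon_*W\Omega^*_{X_\bullet},\qquad N=\sum_{j\geq0}p^j\,\tau_{\leq j}K_W\subset K_W,\qquad T=(K_W/N)[-1].
$$
Then $M$ is the $p$-completion of $K_W$, and $T$ is killed by $p^e$. Pullback defines a map $f\colon\W\Omega^*_X\to M$.
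\end{para}

\begin{introtheorem}\label{thm:A}
(See Theorem \ref{thm:main} and Corollary \ref{cor:criterion}.)
Let $X$ be admissible. Then $f$ induces an isomorphism $\W\Omega_X^*\simeq\sigma_*^eL\eta_p^eM$, and there is a decomposition
$$
\W\Omega^*_X\;\simeq\;M\,\oplus\,\bigoplus_{r=0}^{e-1}\sigma^r_*L\eta_p^r\,T
$$
in $D(X,W)$ under which $f$ is the first projection. The map $f$ is a quasi-isomorphism if and only if $\cH^{\bullet,j}\otimes_Ak$ is exact for every $j\geq1$.
\end{introtheorem}

\begin{remark}
Since $\W_s\Omega^n_X\cong\cH^n(\W\Omega_X^*/p^s)$, the theorem also describes the individual sheaves. In particular, $\bigoplus_{i+j=n}\cH^{i,j}\otimes k$ is a direct summand of $\W_1\Omega^n_X$ (Corollary \ref{cor:W1}). This extends the description by the seminormalization to all degrees. It also shows that Theorem \ref{thm:fernando} implies Steenbrink's vanishing theorem for the Du Bois complex.
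\end{remark}

For proper schemes we obtain the following two statements.

\begin{introtheorem}\label{thm:B}
(See Theorem \ref{thm:lattice}.)
Let $\cX/A$ be proper and admissible. Then $\HH^n(X,\W\Omega^*_X)$ is finitely generated, and
$$
\HH^n(X,\W\Omega^*_X)/\mathrm{torsion}\;\cong\;H^n_{\mathrm{cris}}(X_\bullet/W)\;\cong\;\HH^n(\cX,\DB^\bullet)\otimes_AW.
$$
This is a lattice in $H^n_{\mathrm{rig}}(X)$. The elementary divisors of Frobenius on it are the $p^i$, with multiplicities the Hodge numbers $h^{i,n-i}=\dim_Q\HH^{n-i}(\cX_Q,\DB^i)$.
\end{introtheorem}

Let $\rho^n_r$ be the total rank of the differentials $d_r$ that land in total degree $n$ in the characteristic zero spectral sequence
$$
E_2^{a,b}=\HH^a(\cX_Q,\cH^{\bullet,b})\implies \HH^{a+b}(\cX_Q,\DB^\bullet).
$$

\begin{introtheorem}\label{thm:C}
(See Theorem \ref{thm:torsion}.)
Let $\cX/A$ be proper and admissible. The torsion submodule of $\HH^n(X,\W\Omega_X^*)$ is killed by $p^e$ and has $\bigoplus_{r\geq2}(W/p^{r-1})^{\rho_r^n}$ as a direct summand. If $\cX_Q$ has isolated singularities, the torsion submodule is isomorphic to
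$$
\bigoplus_{r\geq2}\bigl(W/p\oplus W/p^2\oplus\cdots\oplus W/p^{r-1}\bigr)^{\rho^n_r}.
$$
\end{introtheorem}

The \'etale cohomology of a fixed variety in characteristic zero has torsion at only finitely many primes. The analogous statement for $\W\Omega^*$ is false.

\begin{introcorollary}\label{cor:D}
(See Corollary \ref{cor:example}.)
There is a projective scheme $\cX$ over $\Z$, with generic fibre a surface, such that $\HH^2(\cX_{\F_p},\W\Omega^*)$ has nonzero torsion for all large $p$. For these $p$, saturated de Rham--Witt cohomology violates the Mayer--Vietoris sequence for a closed cover, so it does not satisfy cdh descent.
\end{introcorollary}

\begin{para}
The proof has three steps. First we show that the Du Bois complex is a retract of the de Rham complex of an infinitesimal neighbourhood of some \emph{finite} order. This refines results of Bloom--Herrera \cite{BH} and Hartshorne \cite{Har}. We prove it over the Weyl algebra, using Saito's induced modules \cite{Sai}, so that it spreads out with an order independent of $p$. Second, the divided Frobenius of Mazur, Berthelot--Ogus and Fontaine--Messing \cite{Maz,BO,FM} identifies $L\eta_pM$ with the completion of $N$. It follows that the tower $L\eta_p^rM$ stabilizes. Third, a contraction argument in the style of Dwork, which uses Theorem \ref{thm:fernando}, identifies the stable value with $\W\Omega_X^*$.

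The idea of obtaining $\W\Omega^*$ from a crystalline complex by iterating $L\eta_p$ comes from \cite[\S9]{BLM}. The interaction of Frobenius with $\DB^0$ at large primes was studied in \cite{BST}. The complex $\cH^{\bullet,0}$ is the complex of h-differentials of \cite{HJ}, whose Poincar\'e lemma is investigated in \cite{Jor}.

We make no claim in small characteristic, and we give no explicit bound on $p$. The next example shows that no bound can depend on the dimension alone.
\end{para}

\begin{example}
Let $k$ be algebraically closed, $Y$ a smooth projective curve of genus $>p+1$, and $L$ a general line bundle of degree $1$. Then $H^1(Y,L^p)\neq0$, and Frobenius maps $H^1(Y,L)$ onto it by Raynaud's theorem on the theta divisor \cite{Ray}. Let $X$ be the cone $\Spec\bigoplus_aH^0(Y,L^a)$, resolved by the total space $\widetilde X$ of $L^{-1}$. Choose $\xi\in H^1(Y,L)$ with $\xi^p\neq0$. Since $p$-th powers are closed, $\xi^p$ defines a class in $\HH^1(X,M/p)$ with nonzero image in $H^1(\widetilde X,\cO)$. But classes coming from $\W\Omega_X^*/p$ are represented by global $1$-forms, so they vanish in $H^1(\widetilde X,\cO)$. Hence $f$ has no section.
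\end{example}

\section{Preliminaries on d\'ecalage}

\begin{para}
A \emph{$p$-equivalence} is a map of complexes which becomes a quasi-isomorphism after derived reduction modulo $p$, or equivalently after derived $p$-completion. For a $p$-torsionfree complex $L$, put
$$
(\eta L)^n=\{x\in p^nL^n:\dd x\in p^{n+1}L^{n+1}\}.
$$
We recall some facts from \cite[\S\S2.4, 7.2]{BLM}. One has $H^n(\eta L)\cong H^n(L)/H^n(L)[p]$. The functor $\eta$ preserves quasi-isomorphisms and $p$-equivalences. It induces an additive functor $L\eta_p$ on the derived category, which we also denote by $\eta$. On a saturated Dieudonn\'e complex $L$, the map $\varphi$ given by $p^nF$ in degree $n$ is an isomorphism $L\to\eta L$.
\end{para}

\begin{lemma}\label{lem:surj}
For $L$ as above and $r\geq 0$, the rule $x\mapsto p^{rn}x$ defines a natural surjection $H^n(L/p^{r+1})\to H^n((\eta^rL)/p)$.
\end{lemma}
\begin{proof}
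We have $(\eta^rL)^n=\{p^{rn}x:\dd x\in p^rL\}$, and such an element is a cocycle modulo $p\,\eta^rL$ exactly when $\dd x\in p^{r+1}L$. If $x=p^{r+1}y+\dd z$, then $p^{rn}x=p\cdot p^{rn}(p^ry)+\dd\bigl(p^{r(n-1)}(p^rz)\bigr)$ has class zero.
\end{proof}

\begin{lemma}\label{lem:contraction}
Let $y\colon L\to L'$ be a map in $D(\Z)$, with $L'$ derived $p$-complete. If $y=p\,vyu$ for endomorphisms $u$ of $L$ and $v$ of $L'$, then $y=0$.
\end{lemma}
\begin{proof}
The endomorphism $1-p\,R\Hom(u,v)$ of the derived $p$-complete complex $R\Hom(L,L')$ is a $p$-equivalence, hence an isomorphism.
\end{proof}

\begin{para}
Our double complexes $L^{i,j}$ lie in the first quadrant. The horizontal differential $\dd$ raises $i$, and the vertical differential $\partial$ raises $j$. We use the same letter for the total complex. We write $\eta^hL$, $\eta^vL$ and $\eta L$ for the result of applying $\eta$ to the rows, to the columns, and to the total complex.
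\end{para}

\begin{lemma}\label{lem:double}
Let $L$ be a $p$-torsionfree double complex.
\begin{enumerate}
\item We have $\eta L\subset\eta^hL$.
\item Suppose $L^{i,j}=0$ for $i>d$, and put $L'^{\,i,j}=p^{d-i}L^{i,j}$. Then $\eta L'=p^d\eta^vL$ and $\eta^hL'=p^dL$.
\item If the columns have $p$-torsionfree cohomology $H^{i,j}$, then $\eta^vL=\sum_jp^j\tau_{\leq j}L$, and the columns of $L/\eta^vL$ have cohomology $H^{i,j}/p^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $(x_{ij})\in(\eta L)^n$. If $j\geq1$, then $x_{ij}\in p^{i+1}L^{i,j}\subset(\eta^hL)^{i,j}$. For $j=0$, the element $\dd x_{n,0}$ is a component of the total differential, so it is divisible by $p^{n+1}$.

(2) The differential $\dd$ of $L'$ is divisible by $p$. This gives the second equality. It also shows that an element of $p^nL'$ of total degree $n$, which has components $x_{ij}\in p^{d+j}L^{i,j}$, lies in $\eta L'$ exactly when $\partial x_{ij}\in p^{d+j+1}L^{i,j+1}$ for all $i,j$.

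(3) Suppose $\partial x=py$. Then $y$ is a cocycle whose class is killed by $p$, so $y=\partial z$, and $x-pz$ is a cocycle. Thus $(\eta^vL)^{i,j}=p^j\ker(\partial)+p^{j+1}L^{i,j}$, which is the first claim. The vertical cohomology of $\eta^vL$ therefore maps isomorphically onto $p^jH^{i,j}$, which gives the second.
\end{proof}

\section{Spreading out the Du Bois complex}

\begin{para}\label{para:spread}
Let $A$, $Q$, $\cX$ and $d$ be as in \ref{para:intro_setup}. To \emph{shrink} $A$ is to invert a nonzero element. By \cite[Exp.~I]{GNPP}, there is a finite semisimplicial scheme $\epsilon\colon \cX_{\bullet,Q}\to\cX_Q$ of cohomological descent whose $q$-th term is smooth over $Q$, proper over $\cX_Q$, and of dimension $\leq d-q$. It is assembled from finitely many abstract blow-up squares. After shrinking, we may assume the following:
\begin{enumerate}
\item[(a)] $A$ is smooth over $\Z$, and $\cX$ is flat over $A$ with fibres of dimension $\leq d$;
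\item[(b)] the hyperresolution and its abstract blow-up squares extend over $A$, with $\cX_q$ proper over $\cX$ and smooth over $A$ of relative dimension $\leq d-q$;
\item[(c)] the coherent sheaves $\cH^{i,j}=R^j\epsilon_*\Omega^i_{\cX_\bullet/A}$ are flat over $A$.
\end{enumerate}
The dimension bound in (b) gives $e\leq d$.
\end{para}

\begin{para}\label{para:cech}
Choose a finite affine cover of each $\cX_q$, and replace it by the common refinement of the pullbacks of these covers along all iterated face maps, including the identity. The resulting indexed covers are compatible with the face maps. Let $\mathcal F$ be a functor from algebras to complexes, and let $U$ be an affine open of $\cX$ or of a base change of $\cX$. Apply $\mathcal F$ to the \v Cech nerves of our covers, restricted over $U$, and combine the \v Cech and semisimplicial degrees into one vertical degree. This gives a double complex $\check{\mathcal F}(U)$ with a map $\mathcal F(\cO(U))\to\check{\mathcal F}(U)$. Each row is a finite sum of values of $\mathcal F$ on smooth algebras of relative dimension $\leq d$.

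For $\mathcal F=\Omega^\bullet_{-/A}$ we obtain the double complex $K$. Its terms are quasicoherent and $A$-flat, it vanishes for $i>d$, and its columns have cohomology $\cH^{i,j}$. Since $A$ has finite global dimension, (c) implies that the cokernels of $\partial$ are $A$-flat. Hence $\cH^{i,j}$ and $\tau_{\leq j}K$ commute with every base change of $A$.
\end{para}

\begin{para}\label{para:In}
Let $\Lambda$ be a ring, and let $B=P/J$ with $P$ a polynomial $\Lambda$-algebra. Put
$$
\cI^P_n=\bigl[\,P/J^n\to\Omega^1_{P/\Lambda}/J^{n-1}\to\Omega^2_{P/\Lambda}/J^{n-2}\to\cdots\bigr].
$$
Suppose that $n!$ is invertible in $\Lambda$. By the filtered Poincar\'e lemma, $\cI^P_n$ is then independent of the presentation up to natural quasi-isomorphism, and it is compatible with localization. Indeed, adjoining a variable to $P$ and to $J$ adds only summands of weights $1,\dots,n-1$ in that variable, and the Euler vector field contracts these. The same decomposition shows that the $\Lambda$-flatness of $P/J,\dots,P/J^n$ is a local condition which does not depend on the presentation.

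Write $\cI_n(B)$ for the complex attached to the polynomial algebra on the \emph{set} $B$. It is strictly functorial in $B$. For an $A$-algebra $\Lambda$ and $n>d$, pullback of forms gives maps of presheaves on the affine opens of $\cX_\Lambda$,
$$
\cI_n\to\tau_{\leq0}K_\Lambda\subset K_\Lambda .
$$
Let $G_n$ be the homotopy fibre of the composite. On any affine open, a finite presentation identifies $\cI_n$ with a complex whose terms are quasicoherent. So the sections of $\cI_n$, $K_\Lambda$ and $G_n$ over an affine open compute the hypercohomology of their sheafifications.
\end{para}

\begin{proposition}\label{prop:prozero}
For every $n>d$ there is an $m\geq n$ with the following property. After shrinking $A$, for every $A$-algebra $\Lambda$, the map $G_m\to G_n$ is zero in the derived category of presheaves of $\Lambda$-modules on the affine opens of $\cX_\Lambda$.
\end{proposition}

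\begin{para}\label{para:weyl}
We first treat an affine open $U=\Spec P/J$ of $\cX$, with $P=A[x_1,\dots,x_s]$. Let $G_n^P$ be the homotopy fibre of $\cI_n^P\to K(U)$, and let $\sD=P\langle\theta_1,\dots,\theta_s\rangle$ be the Weyl algebra, where $\theta_a$ acts as the derivative in $x_a$. A dg module $L$ over $\Omega_{P/A}^\bullet$ gives a complex of right $\sD$-modules $L^\sD=L\otimes_P\sD$, with differential
$$
\ell\otimes\xi\longmapsto\dd\ell\otimes\xi+\sum_a(\dd x_a\wedge\ell)\otimes\theta_a\xi .
$$
Take $L$ to be $\cI_n^P$, $K(U)$ or $G_n^P$. The filtration by form degree is finite, and its graded pieces are $P$-linear complexes with bounded, finitely generated cohomology. Since $P$ is regular of finite dimension, we deduce two facts by passing to graded pieces:
\begin{enumerate}
\item $L^\sD$ is a perfect complex of $\sD$-modules;
\item if a left $\sD$-module $E$ is Tor-independent over $P$ of the terms of $L$, then $L^\sD\otimes^L_\sD E\simeq L\otimes_PE$.
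\end{enumerate}
\end{para}

\begin{lemma}\label{lem:weyl}
For every $n>d$ there is an $m\geq n$ such that, after shrinking $A$, the map $(G_m^P)^\sD\to(G_n^P)^\sD$ is zero in the derived category of right $\sD$-modules.
\end{lemma}
\begin{proof}
By perfectness, we may replace $A$ by $Q$. Let $Y$ be the homotopy colimit over $n$ of the perfect complexes of left modules $R\Hom_\sD((G_n^P)^\sD,\sD)$. By compactness and biduality, it suffices to show that $Y=0$. A complex over the Noetherian ring $P$ vanishes if its derived fibres at all points vanish \cite[Lemma 2.12]{Nee}. Every residue field of $P$ embeds in $\C$, and the formation of $Y$ commutes with extension of the base field. So we may assume that the base field is $\C$, and we must show that $\C(x)\otimes^L_PY=0$ for each closed point $x$.

By Taylor's formula, the left module $\widehat P_x$ is the $\C$-linear dual of the right module $\sD/\mathfrak m_x\sD$. The dual of $\C(x)\otimes_P^LY$ is therefore
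$$
R\Hom_\sD(Y,\widehat P_x)\simeq R\varprojlim_n\,\bigl(G_n^P\otimes_P\widehat P_x\bigr).
$$
This vanishes if $x\notin U$, so suppose $x\in U$. Then $R\varprojlim_n(\cI_n^P\otimes_P\widehat P_x)$ is the de Rham complex of a power series ring, which is quasi-isomorphic to $\C$.

By the theorem on formal functions, $K(U)\otimes_P\widehat P_x$ maps quasi-isomorphically, column by column, to the \v Cech--de Rham complex of the formal completion of $\cX_\bullet$ along $\epsilon^{-1}(x)$. By \cite[Theorem IV.1.1]{Har}, the latter computes the singular cohomology of the semisimplicial space $\epsilon^{-1}(x)(\C)$. This cohomology is $\C$, by cohomological descent and proper base change. The map between the two copies of $\C$ preserves $1$, so its fibre is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prozero}.]
By the last sentence of \ref{para:In}, we may work in the derived category of sheaves. Let $U$ and $m$ be as in Lemma \ref{lem:weyl}. Shrink $A$ so that $m!$ is invertible and the $P/J^a$ with $a\leq m$ are $A$-flat. Applying $-\otimes^L_\sD\cO_{\mathbb A^s_\Lambda}$ and using \ref{para:weyl}(2), we find that $G_m\to G_n$ vanishes on $U_\Lambda$ for every $\Lambda$.

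Now cover $\cX$ by affine opens $U_1,\dots,U_c$. Choose $n=n_0\leq n_1\leq\dots\leq n_c$ so that $G_{n_a}\to G_{n_{a-1}}$ vanishes on $U_{a,\Lambda}$. Then $m=n_c$ works, by induction and the following general fact. On a space $V\cup V'$, if a map $u\colon L_0\to L_1$ vanishes on the open set $V$, and $u'\colon L_1\to L_2$ vanishes on the open set $V'$, then $u'u=0$. To see this, note that $u$ factors through $i_*i^*L_0$, where $i$ is the inclusion of the complement of $V$. That object is extended by zero from $V'$, so a map out of it vanishes as soon as it vanishes on $V'$.
\end{proof}

\begin{definition}\label{def:admissible}
Put $n_0=2d+2$. The data $(A,\cX,\cX_\bullet)$ are \emph{admissible} if they satisfy (a)--(c) of \ref{para:spread} and the following conditions.
\begin{enumerate}
\item[(d)] For some $m\geq n_0$, the conclusion of Proposition \ref{prop:prozero} holds for $G_m\to G_{n_0}$, the integer $m!$ is invertible in $A$, and the rings $P/J^a$ with $a\leq m$ are $A$-flat for local presentations $P/J$ of $\cX$.
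\item[(e)] If $\cX$ is proper, the $A$-modules $\HH^j(\cX,K^{i,\bullet})$ are free, and each graded $A[t]$-module
$$
\mathcal R^n=\bigoplus_{b\geq0}\HH^n(\cX,\tau_{\leq b}K)\,t^b
$$
is a finite direct sum of shifts of modules $A[t]$ and $A[t]/t^a$.
\end{enumerate}
\end{definition}

All of these conditions hold after shrinking. For (e), note that $\mathcal R^n$ is finitely generated over $A[t]$, and that it has the required form over $Q[t]$.

\begin{corollary}\label{cor:section}
For admissible data and any $A$-algebra $\Lambda$, the map $\cI_{n_0}\to K_\Lambda$ has a section in the derived category of presheaves. Hence so does $\tau_{\leq0}K_\Lambda\to K_\Lambda$.
\end{corollary}
\begin{proof}
The boundary map $K_\Lambda\to G_{n_0}[1]$ factors through $G_m[1]$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $\cX\to S$ be a separated morphism of schemes of finite type over $\Z$. There is a $p_0$ such that every nonempty fibre over a perfect field of characteristic $p>p_0$ is admissible.
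\end{lemma}
\begin{proof}
We use Noetherian induction, and may take $S$ integral. If its function field has positive characteristic, we exclude that prime. Otherwise, over a dense affine open of $S$ the family is either empty or admissible.
\end{proof}

\section{The comparison theorem}

\begin{para}\label{para:setting}
Fix admissible data and a map $A\to k$. Since $A$ is smooth over $\Z$, this map lifts to $A\to W$. From now on $K$, $\cH^{i,j}$, $\cI_n$ and $G_n$ are taken over $W$. Note that $p>m\geq n_0$.

We work with presheaves on the affine opens $U$ of $\cX_W$, so that $\eta$ and $p$-completion are computed on sections. We regard $\W\Omega_X^*$ as the presheaf $U\mapsto\W\Omega^*_{\cO(U)/p}$. We take $M=\check{\mathcal F}$ for the functor $\mathcal F(B)=\W\Omega^*_{B/p}$. Both are termwise $p$-torsionfree and $p$-complete. Sheafifying and restricting to $X$ commutes with $\eta$, and turns our statements into statements in $D(X,W)$.

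The de Rham--Witt sheaves are acyclic on affines \cite[\S5.2]{BLM}. So $M$ represents $R\epsilon_*W\Omega^*_{X_\bullet}$. Moreover, the hypercohomology of $\W\Omega_X^*$, or of any direct summand of it, is computed by the \v Cech complex of a finite affine cover.
\end{para}

\begin{para}\label{para:C}
We link $\W\Omega^*$ to de Rham complexes through a functorial crystalline complex. Let $B$ be a flat $W$-algebra of finite type such that $R=B/p$ has dimension $\leq d$. Let $P=W[x_b:b\in B]$, and let $J$ be the kernel of $P\to B$. Let $D\subset P[1/p]$ be the $P$-subalgebra generated by the $x^a/a!$ for $x\in J$. Let $J^{[a]}\subset D$ be the ideal generated by the products $\prod x_l^{a_l}/a_l!$ with $x_l\in J$ and $\sum a_l\geq a$. Put
$$
C(B)=D\otimes_P\Omega^\bullet_{P/W},\qquad \Fil^aC(B)^i=J^{[a-i]}\otimes_P\Omega^i_{P/W}.
$$
If $\Spec B$ is smooth over $W$ or is open in $\cX_W$, then $P/J^a$ is $p$-torsionfree for $a\leq m$. Since $m<p$, it follows that $C(B)/\Fil^a=\cI_a(B)$ for these $a$.

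Let $\varphi$ be the Frobenius lift on $P$ with $\varphi(x_b)=x_b^p$. The map $P\to W(R)$ given by $x_b\mapsto[\bar b]$ commutes with Frobenius. It induces a $\varphi$-equivariant map of differential graded algebras $w\colon\Omega^\bullet_{P/W}\to\W\Omega_R^*$.
\end{para}

\begin{lemma}\label{lem:divisibility}
The maps $\varphi$ and $w$ extend to $C(B)$, functorially in $B$. We have $\varphi(\Fil^aC(B))\subset p^aC(B)$ for $a<p$, and $w(\Fil^{n_0}C(B))\subset p^{d+1}\W\Omega_R^*$.
\end{lemma}
\begin{proof}
For $x\in J$ we have $\varphi(x)\in x^p+pP\subset pD$, and $w(x)$ comes from $VW(R)$. A product of $a\geq1$ elements of $VW(R)$ is divisible by $p^{a-1}$. So if $z=\prod x_l^{a_l}/a_l!$ with $\sum a_l=a\geq1$, then $\varphi(z)$ is divisible by $p^{a-v_p(a!)}$ and $w(z)$ is divisible by $p^{a-v_p(a!)-1}$. Moreover, $a-v_p(a!)\geq\min(a,p-1)$. This gives both extensions.

The first inclusion follows because $\varphi$ is divisible by $p^i$ on $\Omega^i_{P/W}$. For the second, Theorem \ref{thm:fernando} lets us restrict to degrees $i\leq d$, where $n_0-i-1\geq d+1$.
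\end{proof}

\begin{lemma}\label{lem:exhaust}
For every $\xi\in H^*(\W\Omega_R^*/p)$ and all large $r$, the class $\varphi^r\xi\in H^*((\eta^r\W\Omega^*_R)/p)$ lies in the image of $\eta^r(w)$.
\end{lemma}
\begin{proof}
The map $\varphi$ lifts Frobenius on $D$, because both $\varphi(z)$ and $z^p$ lie in $pD$ for $z\in J^{[1]}$. So $C=C(B)$ is a Dieudonn\'e algebra, and $w$ extends to a map of strict Dieudonn\'e algebras $\W\Sat(C)\to\W\Omega_R^*$.

The $\F_p$-algebra $\W_1\Sat(C)^0$ is reduced \cite[Lemma 3.6.1]{BLM}. Hence the map to it from $P$ kills $J$ and factors through $R$. By the universal property of $\W\Omega^*_R$, the map $\W\Sat(C)\to\W\Omega_R^*$ has a section. Finally, $\Sat(C)$ is the colimit of the $\eta^rC$ along $\varphi$, and $\Sat(C)\to\W\Sat(C)$ is a $p$-equivalence \cite[\S\S2.3, 2.7, 2.8]{BLM}.
\end{proof}

Put $C'(B)=\sum_{a=0}^dp^{d-a}\Fil^aC(B)$. The next lemma collects classical facts \cite{BO,FM} in the form we need.

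\begin{lemma}\label{lem:smooth}
If $B$ is smooth over $W$ of relative dimension $\leq d$, the following maps are $p$-equivalences:
\begin{gather*}
\Fil^aC(B)\to\Omega^{\geq a}_{B/W},\qquad C'(B)\to p^{d-\bullet}\Omega^\bullet_{B/W},\\
w\colon C(B)\to \W\Omega_R^*,\qquad p^{-d}\varphi\colon C'(B)\to C(B).
\end{gather*}
\end{lemma}
\begin{proof}
For smooth $B$, the divided power envelope of $J$ is $p$-torsionfree, so it equals $D$. The first map is then handled by the filtered crystalline Poincar\'e lemma \cite[\S\S6--7]{BO}, after passing to the colimit over finite sets of variables. The second follows, since $C'(B)$ has a finite filtration whose graded pieces are $\Fil^d$ and the $\Fil^a/\Fil^{a+1}$ for $a<d$.

For the other two maps, choose a Frobenius lift on the $p$-completion $\widehat B$. Form the analogue $\widetilde C$ of $C(B)$ for the surjection $P\otimes_W\widehat B\to\widehat B$, using $p$-completed forms on $\widehat B$. The maps $C(B)\to\widetilde C\leftarrow\widehat\Omega^\bullet_{B/W}$ are filtered $p$-equivalences which commute with $\varphi$. The Frobenius lift defines a map $\widehat B\to W(R)$, through which $w$ extends to $\widetilde C$. So we may replace $C(B)$ by $\widehat\Omega^\bullet_{B/W}$. The assertion about $w$ is now \cite[Theorem 1.1.2]{BLM}. The assertion about $p^{-d}\varphi$ is the Cartier isomorphism.
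\end{proof}

\begin{para}
The rows of $M$ are saturated Dieudonn\'e complexes, so $\varphi\colon M\to\sigma_*\eta^hM$ is an isomorphism. Using Lemma \ref{lem:double}(1), define
$$
\beta\colon\sigma_*\eta M\subset\sigma_*\eta^hM\xrightarrow{\ \varphi^{-1}}M,\qquad g_r=\eta^r(f)\circ\varphi^r\colon\W\Omega^*_X\to\sigma_*^r\eta^rM .
$$
These maps are $W$-linear. We have $g_0=f$ and $\eta^r(\beta)\circ g_{r+1}=g_r$.
\end{para}

\begin{proposition}\label{prop:beta}
The map $\beta$ is isomorphic to the $p$-completion of the inclusion $N\subset K$. There is a decomposition $\sigma_*\eta M\simeq M\oplus T$ under which $\beta$ is the first projection. The object $T$ is killed by $p^e$, and $\eta^r(\beta)$ is a quasi-isomorphism for $r\geq e$.
\end{proposition}
\begin{proof}
Let $K'^{\,i,j}=p^{d-i}K^{i,j}$ and $\psi=w\circ p^{-d}\varphi$. By Lemma \ref{lem:smooth}, the maps of double complexes
\begin{equation}\label{eq:psi}
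\sigma_*M\xleftarrow{\ \psi\ }\check C'\longrightarrow K'
\end{equation}
are $p$-equivalences on each row. So the horizontal maps in the commutative diagram
$$
\begin{tikzcd}
\sigma_*\eta M\arrow[d,hook]&\eta\check C'\arrow[l]\arrow[r]\arrow[d,hook]&\eta K'\arrow[d,hook]\\
\sigma_*\eta^hM&\eta^h\check C'\arrow[l]\arrow[r]&\eta^hK'
\end{tikzcd}
$$
are $p$-equivalences. The left vertical map is isomorphic to $\beta$, and its source and target are $p$-complete. By Lemma \ref{lem:double}(2) and (3), the right vertical map is $p^dN\subset p^dK$. This proves the first claim.

The inclusion $\tau_{\leq e}K\subset K$ is a quasi-isomorphism on columns. So $T[1]$ is represented by $\tau_{\leq e}K/\eta^v\tau_{\leq e}K$, which is killed by $p^e$. In particular $T$ is $p$-complete, and $\eta^rT=0$ for $r\geq e$. Finally, $N$ contains $\tau_{\leq0}K$, so Corollary \ref{cor:section} gives $N\simeq K\oplus T$.
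\end{proof}

It remains to prove that $g_e$ is a quasi-isomorphism. For the next two lemmas, fix an affine open $\Spec B$ of $\cX_W$ and evaluate all presheaves on it. Write $C=C(B)$ and $\Omega=\W\Omega^*_{B/p}$.

\begin{lemma}\label{lem:onto}
For $1\leq b\leq d+1$, the map $H^*(\Omega/p^b)\to H^*(M/p^b)$ is surjective.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:divisibility}, the reduction of $w$ modulo $p^b$ kills $\Fil^{n_0}$. We obtain a commutative square
$$
\begin{tikzcd}
\cI_{n_0}/p^b\arrow[r]\arrow[d]&\Omega/p^b\arrow[d,"f"]\\
\check\cI_{n_0}/p^b\arrow[r]&M/p^b,
\end{tikzcd}
$$
in which all four complexes are reductions of $p$-torsionfree ones. Since $n_0>d$, Lemma \ref{lem:smooth} shows that the bottom map and the map $\check\cI_{n_0}/p^b\to K/p^b$ are quasi-isomorphisms. So the left map is surjective on cohomology by Corollary \ref{cor:section}, and therefore the right map is too.
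\end{proof}

\begin{lemma}\label{lem:factor}
There is a map $s\colon M\to\Omega$ in $D(\Z)$ such that $w=sfw$.
\end{lemma}
\begin{proof}
Since $\Omega$ and $M$ are $p$-complete, we may replace every complex by its derived $p$-completion. Let $G$ be the fibre of $fw\colon C\to M$. We must show that $G\to C\xrightarrow{w}\Omega$ is zero.

By Lemma \ref{lem:smooth}, the maps $M\leftarrow\check C\to K$ are now isomorphisms, so $G$ is also the fibre of $C\to K$. The map $G\to C/\Fil^{n_0}=\cI_{n_0}$ thus factors through $G_m\to G_{n_0}$, and it vanishes by admissibility. Hence $G\to C$ factors through the inclusion $\iota\colon\Fil^{n_0}C\to C$. It is enough to show that $w\iota=0$.

Lemma \ref{lem:divisibility} provides maps of complexes
$$
w'=p^{-d}w\colon\Fil^{n_0}C\to\Omega,\qquad \varphi'=p^{-n_0}\varphi\colon\Fil^{n_0}C\to C,
$$
and these satisfy $\varphi w'=p^{n_0-d}w\varphi'$. By functoriality, $fw\varphi'$ factors through $\Fil^{n_0}\check C$, whose completion is zero by Lemma \ref{lem:smooth}. So $\varphi'$ factors through $G$. It follows that $\varphi'=\iota u$ for some endomorphism $u$ of $\Fil^{n_0}C$ in the derived category.

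By Theorem \ref{thm:fernando}, $\Omega$ vanishes above degree $d$, so by saturation $F$ is bijective on $\Omega^d$. Thus $v=p^d\varphi^{-1}$ is an endomorphism of the complex $\Omega$: it equals $p^{d-i-1}V$ in degree $i<d$, and $F^{-1}$ in degree $d$. We conclude that
$$
w\iota=p^dw'=v\varphi w'=p^{n_0-d}\,v\,(w\iota)\,u .
$$
Lemma \ref{lem:contraction} now gives $w\iota=0$.
\end{proof}

\begin{theorem}\label{thm:main}
The map $g_r\colon\W\Omega^*_X\to\sigma_*^r\eta^rM$ is a quasi-isomorphism for all $r\geq e$. There is a decomposition $\W\Omega_X^*\simeq M\oplus\bigoplus_{r=0}^{e-1}\sigma_*^r\eta^rT$ under which $f$ is the first projection.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:beta} and $p$-completeness, the first claim reduces to showing that $g_e$ is bijective on mod $p$ cohomology over each affine open. Since $e\leq d$, surjectivity follows from Lemmas \ref{lem:onto} and \ref{lem:surj}.

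Suppose $\xi\in H^*(\Omega/p)$ is killed by $g_e$. By Proposition \ref{prop:beta}, it is killed by $g_r$ for all $r\geq e$. For large $r$, Lemma \ref{lem:exhaust} lets us write $\varphi^r\xi=\eta^r(w)\zeta$. Lemma \ref{lem:factor} then gives
$$
\varphi^r\xi=\eta^r(s)\,\eta^r(f)\,\eta^r(w)\zeta=\eta^r(s)\,g_r\xi=0.
$$
As $\varphi^r\colon\Omega\to\eta^r\Omega$ is an isomorphism, $\xi=0$.

The decomposition follows by applying the additive functor $\sigma_*\eta$ repeatedly to $\sigma_*\eta M\simeq M\oplus T$.
\end{proof}

\begin{para}
Let $\mathcal K=\bigoplus_{b\geq0}(\tau_{\leq b}K)\,t^b$ be the Rees complex. Setting $t=p$ gives an exact sequence
\begin{equation}\label{eq:rees}
0\to\mathcal K\xrightarrow{\ t-p\ }\mathcal K\to N\to0 .
\end{equation}
Exactness in the middle holds because the terms of each $K/\tau_{\leq b}K$ are $p$-torsionfree.
\end{para}

\begin{corollary}\label{cor:criterion}
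The map $f$ is a quasi-isomorphism if and only if $\cH^{\bullet,j}/p$ is exact for all $j\geq1$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, the first condition says that $K/N$ is acyclic. The columns of $K/N$ have cohomology $\cH^{i,j}/p^j$, so the second condition implies the first. Conversely, \eqref{eq:rees} gives
$$
N/p=\mathcal K/(t,p)\simeq\bigoplus_{j\geq0}(\cH^{\bullet,j}/p)[-j],
$$
and the summands with $j\geq1$ map to zero in $K/p$. If $N\to K$ is a quasi-isomorphism, these summands are therefore acyclic.
\end{proof}

\begin{corollary}\label{cor:W1}
The $\cO_X$-module $\W_1\Omega^n_X$ is coherent. As an abelian sheaf,
$$
\W_1\Omega^n_X\;\cong\;\bigoplus_{i+j=n}\cH^{i,j}/p\ \oplus\ \bigoplus_{r=0}^{e-1}\cH^n\bigl(\eta^rT\otimes^L\F_p\bigr).
$$
\end{corollary}
\begin{proof}
The map $F$ identifies $\W_1\Omega_X^n$ with $\cH^n(\W\Omega_X^*/p)$ \cite[Proposition 2.7.1]{BLM}. By \eqref{eq:psi} we have $M/p\simeq K'/p$, and the horizontal differential of $K'/p$ is zero. The formula now follows from Theorem \ref{thm:main}.

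For coherence, work over an affine open with special fibre $\Spec R$. We have maps
$$
\W_1\Omega^n_R\xrightarrow[\sim]{\ g_eF\ }H^n((\eta^eM)/p)\twoheadleftarrow H^n(M/p^{e+1}),
$$
which are $W(R)$-linear when $W(R)$ acts on the last two groups through $F^{e+1}$. The last group is the hypercohomology of $W_{e+1}\Omega^*$ on $X_\bullet\times_X\Spec R$. It is finitely generated, because each $X_q\to X$ is proper and Frobenius is finite on the Noetherian ring $W_{e+1}(R)$.
\end{proof}

\begin{remark}
Apply Corollary \ref{cor:W1} and Theorem \ref{thm:fernando} at every closed point of $\Spec A$. We find that $\cH^j(\DB^i)=0$ for $i+j>d$. This is the vanishing theorem of \cite{Ste,GNPP}, which we have not used. When $e=0$, as for quotient and toroidal singularities, the corollary identifies $\W_1\Omega_X^n$ with the reduction of the sheaf of h-differentials.
\end{remark}

\section{The proper case}

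We keep the setting of \ref{para:setting}, and assume that $\cX$ is proper over $A$. The complexes $R\Gamma(\cX_W,L)$ for $L=K,K',N$ then have finitely generated cohomology, so they are already $p$-complete.

\begin{theorem}\label{thm:lattice}
The $W$-module $\HH^n(X,\W\Omega^*_X)$ is finitely generated, and $f$ identifies its quotient by torsion with
$$
H:=\HH^n(X,M)\cong\HH^n(\cX,\DB^\bullet)\otimes_AW .
$$
Moreover, $H[1/p]\cong H^n_{\mathrm{rig}}(X)$ and $H/\varphi H\cong\bigoplus_i(W/p^i)^{h^{i,n-i}}$.
\end{theorem}
\begin{proof}
The complex $R\Gamma(X,\W\Omega_X^*)$ is derived $p$-complete. Its reduction modulo $p$ has finite-dimensional cohomology by Corollary \ref{cor:W1}. Hence its cohomology is finitely generated.

The Hodge spectral sequence of the Du Bois complex degenerates at $E_1$ over $Q$ \cite{DB}. Its $E_1$-terms over $A$ are free, so it also degenerates over $A$, and over $W$. The $p$-equivalences $M\leftarrow\check C\to K$ therefore identify $H$ with the free module $\HH^n(\cX,\DB^\bullet)\otimes_AW$. By Theorem \ref{thm:main}, $f$ maps $\HH^n(X,\W\Omega_X^*)$ onto $H$, with kernel killed by $p^e$.

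Choose a splitting $H=\bigoplus H_i$ of the Hodge filtration, so that $H_i$ is free of rank $h^{i,n-i}$. By degeneration, $\HH^n(\cX_W,K')$ maps isomorphically onto $\bigoplus p^{d-i}H_i$. Under this identification, \eqref{eq:psi} says that
$$
p^{-d}\varphi\colon\bigoplus_i p^{d-i}H_i\to H
$$
is bijective. This gives the formula for $H/\varphi H$.

Finally, on proper schemes rigid cohomology takes abstract blow-up squares to homotopy cartesian squares, by the excision sequence for compact supports. On smooth proper schemes it agrees with rational crystalline cohomology \cite{Ber}. By \ref{para:spread}(b), it follows that $R\Gamma_{\mathrm{rig}}(X)\simeq R\Gamma_{\mathrm{rig}}(X_\bullet)\simeq R\Gamma(X,M)[1/p]$.
\end{proof}

\begin{theorem}\label{thm:torsion}
The torsion submodule of $\HH^n(X,\W\Omega_X^*)$ is $\bigoplus_{a=0}^{e-1}\sigma_*^a\HH^n(X,\eta^aT)$. It is killed by $p^e$, and
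$$
\HH^n(X,T)\cong\bigoplus_{r\geq2}(W/p^{r-1})^{\rho^n_r}.
$$
Suppose that on $\cX_Q$ the sheaves $\cH^j(\DB^i)$ with $j\geq1$ have finite support, as they do for isolated singularities. Then the torsion submodule is isomorphic to $\bigoplus_{r\geq2}\bigoplus_{a=1}^{r-1}(W/p^a)^{\rho_r^n}$.
\end{theorem}
\begin{proof}
The description of the torsion submodule and the bound $p^e$ follow from Theorems \ref{thm:main} and \ref{thm:lattice}. Since $N\simeq K\oplus T$, the module $\HH^n(X,T)$ is the torsion submodule of $\HH^n(\cX_W,N)$.

By Definition \ref{def:admissible}(e), the modules $\mathcal R^n$ are $A$-free. Hence $\HH^n(\cX_W,\mathcal K)=\mathcal R^n\otimes_AW$. Multiplication by $t-p$ is injective on these modules, so \eqref{eq:rees} gives
$$
\HH^n(\cX_W,N)=(\mathcal R^n\otimes_AW)/(t-p).
$$
A summand $Q[t]/t^{r-1}$ of $\mathcal R^n\otimes_AQ$ records a class that first appears in some $\tau_{\leq b}$ and first dies in $\tau_{\leq b+r-1}$. Such classes are exactly the targets of $d_r$ in the spectral sequence of this filtration, so there are $\rho^n_r$ of these summands. Setting $t=p$ gives the formula for $\HH^n(X,T)$.

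Under the last hypothesis, flatness shows that $T$ is supported on finitely many closed points of $X$. So $R\Gamma(X,\eta^aT)=\eta^aR\Gamma(X,T)$, and $\HH^n(X,\eta^aT)$ is the quotient of $\HH^n(X,T)$ by its $p^a$-torsion. Summing over $a$ completes the proof.
\end{proof}

\begin{para}
Our example uses a classical plane branch which is not quasihomogeneous (compare \cite{Zar}). Let $Z\subset\mathbb P^2_{\mathbb Q}$ be the closure of the curve $(x,y)=(t^3,\,t^7+t^8)$. It is defined by a form $h$ of degree $8$ with integer coefficients. Let $\cX\subset\mathbb P(1,1,1,8)_\Z$ be given by $z(z-h)=0$. It is the union of two planes $S_1$ and $S_2$, which meet along the curve $h=0$.
\end{para}

\begin{corollary}\label{cor:example}
For all large $p$, the group $\HH^2(\cX_{\F_p},\W\Omega^*)$ has nonzero torsion, and there is no Mayer--Vietoris sequence in saturated de Rham--Witt cohomology for the cover of $\cX_{\F_p}$ by its two planes.
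\end{corollary}
\begin{proof}
Work first over $\mathbb Q$. Let $\nu\colon\widetilde Z\to Z$ be the normalization and $Z^{\mathrm{sn}}$ the seminormalization, so that $\DB^\bullet_Z=[\cO_{Z^{\mathrm{sn}}}\to\nu_*\Omega^1_{\widetilde Z}]$. There is a filtered exact triangle
$$
\DB^\bullet_{\cX_{\mathbb Q}}\to\Omega^\bullet_{S_1}\oplus\Omega^\bullet_{S_2}\to\DB^\bullet_Z\to .
$$
It shows that $e\leq1$ and that
$$
\cH^{\bullet,1}=\bigl[\,\cO_{Z^{\mathrm{sn}}}/\cO_Z\xrightarrow{\ \dd\ }\nu_*\Omega^1_{\widetilde Z}/\im\Omega^1_{\mathbb P^2}\,\bigr],
$$
a complex with finite support. At the origin, $Z$ has a single branch, whose semigroup of values is generated by $3$ and $7$. So $t^{11}$ is a nonzero germ of $\cO_{Z^{\mathrm{sn}}}/\cO_Z$. It is a cocycle, because
$$
3x\,\dd y-7y\,\dd x=3t^{10}\,\dd t .
$$
Thus $\HH^0(\cH^{\bullet,1})\neq0$ in characteristic zero, and hence also modulo every large $p$. As $e=1$, Lemma \ref{lem:double}(3) gives $T\simeq(\cH^{\bullet,1}/p)[-2]$. So $\HH^2(\cX_{\F_p},T)\neq0$, and the first claim follows from Theorem \ref{thm:torsion}.

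For $Z$ and for the two planes we have $e=0$, so their cohomology is torsionfree for large $p$. The planes have $\HH^1=0$. A Mayer--Vietoris sequence would therefore exhibit $\HH^2(\cX_{\F_p},\W\Omega^*)$ as an extension of two torsionfree modules, which is impossible.
\end{proof}

\section{Future directions}

\begin{para}
Theorem \ref{thm:torsion} shows that the shape of the torsion is independent of $p$ when $e\leq1$, and also when the higher Du Bois sheaves have finite support. In the remaining cases, the summands $\eta^aT$ with $a\geq1$ involve kernels of differential operators modulo powers of $p$, and these may vary with the prime.
\end{para}

\begin{question}
For a fixed proper scheme $\cX$ over $\Z$, is the length of the torsion in $\HH^n(\cX_{\F_p},\W\Omega^*)$ bounded as $p\to\infty$?
\end{question}

\end{document}
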